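\documentclass{article}

\usepackage{amsmath, amssymb, amsthm, fullpage}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\FF}{\mathbb{F}_3}
\newcommand{\gen}{\mathfrak{M}_\alpha}

\def\dnfsym{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}
\newcommand{\dnf}{\mathrel{\dnfsym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\begin{document}

\title{Finite axiomatizability and finite models of stable $\aleph_0$-categorical theories}
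\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Zilber and of Cherlin, Harrington and Lachlan, an $\omega$-stable $\aleph_0$-categorical theory is pseudofinite, and is therefore not finitely axiomatizable. We determine what happens to these two statements when $\omega$-stability is weakened to stability. The second remains true: no stable $\aleph_0$-categorical theory is finitely axiomatizable. The main step is to show that if such a theory is not $\omega$-stable, then arbitrarily large symmetric groups act on the imaginaries algebraic over finite sets of real elements. The first statement becomes false: we construct a stable $\aleph_0$-categorical theory that is not pseudofinite. It is the theory of a generic vector space over $\FF$ with one unary predicate, and the obstruction to finite models is the Ellenberg--Gijswijt bound for cap sets.
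\end{abstract}

\section{Introduction}\label{sec:intro}

Let $T$ be a complete theory with infinite models in a countable language, and assume that $T$ is stable and $\aleph_0$-categorical. Call $T$ \textit{pseudofinite} if each of its sentences has a finite model. Clearly a pseudofinite $T$ is not finitely axiomatizable. Zilber \cite{Zil} proved that $T$ is pseudofinite if it is totally categorical, and Cherlin, Harrington and Lachlan \cite{CHL} extended this to all $\omega$-stable $T$. Lachlan had conjectured in \cite{Lac} that $T$ is always $\omega$-stable. Hrushovski \cite{Hru88} refuted the conjecture with a generic structure built from a rank function with an irrational weight, of the kind later studied by Baldwin and Shi in \cite{BdSh}. The proofs in the $\omega$-stable case depend on local modularity. Pseudofiniteness in turn forces local modularity in finite rank (Pillay \cite{Pil1}), but it does not do so in general, as Gunatilleka \cite{Gun} showed using Baldwin--Shi hypergraphs. So two questions remain for arbitrary $T$: can $T$ be finitely axiomatizable, and must $T$ be pseudofinite? We show that the answer to both is no.

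Section \ref{sec:prelim} sets up notation and introduces finitely based types and the rank function that we use. Section \ref{sec:known} states the results that we quote and derives a few consequences of them.

In Section \ref{sec:symmetric} we prove a structural result, Theorem \ref{thm:symmetric}. If $T$ is not $\omega$-stable, then for every $n$ there are a finite set $A$ of real elements and $n$ imaginaries algebraic over $A$ on which the automorphisms fixing $A$ induce the full symmetric group. It follows (Corollary \ref{cor:multiplicity}) that Lachlan's conjecture is true for those theories in which some positive integer divides the multiplicity of no type over a finite real set.

In Section \ref{sec:axioms} we deduce Theorem \ref{thm:notFA}: \textit{no stable $\aleph_0$-categorical theory is finitely axiomatizable}. Theorem \ref{thm:Ck} says more when $T$ is not $\omega$-stable. In that case $T$ cannot be axiomatized over its universal part using boundedly many variables, even with counting quantifiers. Macpherson \cite{Mac} conjectured that a finitely axiomatizable $\aleph_0$-categorical theory has the strict order property, and proved this when algebraic closure is trivial. Lippel \cite{Lip} obtained related results under another hypothesis on algebraic closure. Our theorem gives Macpherson's statement for all NIP theories (Corollary \ref{cor:NIP}). The idea of playing finite axiomatizability against the finite groups that act on algebraic closures is due to Hrushovski \cite{Hru94}, who used it to show that finitely axiomatizable $\aleph_1$-categorical theories are locally modular; see also Ivanov and Macpherson \cite{IM}. Lemma \ref{lem:primes} is an instance of that idea. Our contribution is Theorem \ref{thm:symmetric}, which produces the required groups from the failure of $\omega$-stability alone.

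In Section \ref{sec:generic} we build a generic structure consisting of a vector space over $\FF$ and a subset that contains no affine line. Theorems \ref{thm:categorical} and \ref{thm:stable} show that its theory is $\aleph_0$-categorical and stable. The method is that of \cite{Hru88} (see \cite{Wag} and \cite{BBHS} for accounts), and the rank function has the same shape as the one for Poizat's coloured fields \cite{Poi}.

In Section \ref{sec:example} we write down a sentence of this theory that has no finite model. This gives Theorem \ref{thm:notPSF}: \textit{there is a stable $\aleph_0$-categorical theory that is not pseudofinite}. The point is that free amalgamation allows a line-free set to be larger than the theorem of Ellenberg and Gijswijt \cite{EG} permits in a finite space. There are two close precedents. Djordjevi\'c \cite{Djo} showed that Hrushovski's stable pseudoplanes lack the finite \textit{sub}model property, which does not exclude finite models. Macpherson and Tent \cite{MT} showed by a counting argument that certain supersimple $\aleph_0$-categorical groups are not pseudofinite, but those groups are unstable. Our argument uses the vector space, and it does not decide whether Hrushovski's original pseudoplanes are pseudofinite (see \cite{Kop} for a recent discussion of such questions).

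\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, a theory is complete and one-sorted, has infinite models, and is written in a countable language.

\subsection{General conventions}

\begin{notation}
We write $\MM$ for a monster model of the theory under discussion. Elements, tuples and small subsets of $\MM$ are called \textit{real}, and a \textit{$1$-type} is the type of a single real element. In statements about general stable theories, elements and sets that are not said to be real may come from $\MM^{eq}$. The operators $\acl$ and $\dcl$ are always computed in $\MM^{eq}$. In a stable theory $\Cb(a/C)\subseteq\acl(C)$ is the canonical base of $\stp(a/C)$, and $U$ is the Lascar rank. The \textit{multiplicity} of a type over $A$ is the number of its extensions to $\acl(A)$.
\end{notation}

We use basic stability theory as presented in Chapter 1 of \cite{Pil2}. In particular, in a stable theory a Morley sequence is an indiscernible set, the canonical base of a stationary type is definable over any infinite Morley sequence of it, and two stationary types with a common infinite Morley sequence are parallel.

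\begin{remark}\label{rmk:RN}
Let $T$ be $\aleph_0$-categorical and let $B$ be finite. By the Ryll-Nardzewski theorem, each sort of $\MM^{eq}$ has finitely many $B$-invariant subsets, and all of them are definable. Hence each sort carries finitely many $B$-invariant equivalence relations, and so it has finitely many strong types over $B$.
\end{remark}

\subsection{Finitely based types}

\begin{defn}
Let $a$ be a finite tuple. We call $\tp(a/C)$ \textit{finitely based} if $a\dnf_{C_0}C$ for some finite $C_0\subseteq C$.
\end{defn}

\begin{lemma}\label{lem:finbased}
Let $T$ be stable and $\aleph_0$-categorical. Then $\tp(a/C)$ is finitely based if and only if $\Cb(a/C)\subseteq\acl(F)$ for some finite set $F$. In particular, the property depends only on the parallelism class of $\stp(a/C)$.
\end{lemma}

\begin{proof}
The forward direction is clear. For the converse we may assume that $F$ is real. Let $\mathbf{q}$ be the global non-forking extension of $\stp(a/C)$, let $a'$ realize $\mathbf{q}|\acl(F)$, and choose a finite real tuple $b$ with $Fa'\subseteq\dcl(b)$. An automorphism that fixes $b$ preserves $\tp(a'/\acl(F))$, and so it preserves the global non-forking extension $\mathbf{q}$ of that type. Hence $\Cb(a/C)\subseteq\dcl(b)$.

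For a finite tuple $c$ from $\Cb(a/C)$, the group $\Aut(\MM/c)$ is determined by the invariant equivalence relation on the orbit of $b$ that relates $g(b)$ to $h(b)$ when $g(c)=h(c)$. By Remark \ref{rmk:RN} only finitely many groups arise. If $c$ is chosen with $\Aut(\MM/c)$ minimal, then $\Cb(a/C)\subseteq\dcl(c)$. Now take a finite $C_0\subseteq C$ with $c\in\acl(C_0)$. Then $a\dnf_{C_0}C$.
\end{proof}

\subsection{The rank function}\label{subsec:rank}

The notions in this subsection are needed for Sections \ref{sec:generic} and \ref{sec:example}.

\begin{defn}
A subset $P$ of a vector space over $\FF$ is a \textit{cap} if $x+y+z=0$ implies $x=y=z$ for all $x,y,z\in P$. Equivalently, $P$ contains no affine line.
\end{defn}

\begin{defn}
A \textit{space} is a structure in the language $\{+,-,0,P\}$ consisting of a vector space over $\FF$ and a subset $P$. Subspaces carry the induced structure. Fix an irrational $\alpha\in(0,1/20)$. For a finite space $A$ put
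\[ \delta(A)=\dim A-\alpha|P^A|. \]
A finite subspace $A$ of a space $V$ is \textit{strong} in $V$, written $A\leq V$, if $\delta(A)\leq\delta(B)$ for every finite subspace $B$ with $A\subseteq B\subseteq V$.
\end{defn}

\begin{fact}\label{fact:rank}
Let $A,B,C$ be finite subspaces of a space $V$. Let $e(B,C)$ be the number of points of $P$ that lie in $B+C$ but not in $B\cup C$.
\begin{enumerate}
\item $\delta(B+C)=\delta(B)+\delta(C)-\delta(B\cap C)-\alpha\, e(B,C)$.
\item If $A\subsetneq B$, then $\delta(A)\neq\delta(B)$.
\item If $A\leq V$ and $X$ is a subspace of $V$, then $A\cap X\leq X$.
\item If $A\leq B\leq V$, then $A\leq V$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (1) is inclusion--exclusion, and (2) holds because $\alpha$ is irrational. For (3), let $Y$ be a finite subspace with $A\cap X\subseteq Y\subseteq X$. Then $A\cap Y=A\cap X$, and (1) gives $\delta(Y)-\delta(A\cap Y)\geq\delta(A+Y)-\delta(A)\geq0$. For (4), if $Y\supseteq A$ is a finite subspace, then $\delta(Y)\geq\delta(Y\cap B)\geq\delta(A)$ by (3).
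\end{proof}

\begin{defn}
Let $A$ be a common subspace of the spaces $B$ and $C$. The \textit{free join} $B\oplus_AC$ is the vector space $B+C$ in which $B\cap C=A$, with $P$ interpreted as $P^B\cup P^C$.
\end{defn}

\section{Known results and some consequences}\label{sec:known}

Apart from basic model theory and stability theory, the proofs of our main theorems rely on the following results.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item An $\aleph_0$-categorical theory with no finite models that is axiomatized by $\forall\exists$ sentences is model complete (Lindstr\"om \cite{Lin}; see also Section 8.3 of \cite{Hod}).
\item A superstable $\aleph_0$-categorical theory is $\omega$-stable (Lachlan \cite{Lac}).
\item An $\omega$-stable $\aleph_0$-categorical theory is one-based. That is, whenever $a_0,a_1,a_2,\ldots$ is an indiscernible sequence, $a_1,a_2,\ldots$ is independent over $a_0$ (\cite{CHL}; see also Chapter 2 of \cite{Pil2}).
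\item An $\omega$-stable $\aleph_0$-categorical theory is pseudofinite (Corollary 7.4 of \cite{CHL}).
\item There is a constant $c$ such that every cap in $\FF^N$ has at most $c\cdot2.756^N$ elements (Ellenberg and Gijswijt \cite{EG}, using the method of Croot, Lev and Pach \cite{CLP}).
\end{enumerate}
\end{thm}

We need (3) in a local form, for a type of finite rank in a theory that may not be superstable.

\begin{lemma}\label{lem:onebased}
Let $T$ be stable and $\aleph_0$-categorical. Let $B$ be a finite real set and let $a$ be a real element with $U(a/B)$ finite. Then $\Cb(a/C)\subseteq\acl(Ba)$ for every $C\supseteq B$.
\end{lemma}

\begin{proof}
We may assume that $a\notin\acl(C)$. The set $Y$ of realizations of $\tp(a/B)$ is then infinite, and it is $B$-definable. Let $\mathcal{Y}$ be the structure on $Y$ with a predicate for each $B$-definable relation. Its theory is stable and $\aleph_0$-categorical. For small $D\subseteq Y$, two tuples from $Y$ have the same type over $D$ in $\mathcal{Y}$ exactly when they have the same type over $BD$ in $\MM$. So dividing over $D$ in $\mathcal{Y}$ agrees with dividing over $BD$ in $\MM$. It follows that the $1$-types of $\mathcal{Y}$ have $U$-rank at most $U(a/B)$. Thus $\mathcal{Y}$ is superstable, and it is one-based by (2) and (3) of Theorem \ref{thm:known}.

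Let $a=a_0,a_1,\ldots$ be a Morley sequence of $\stp(a/C)$. It is an indiscernible sequence of $\mathcal{Y}$, so $a_1,a_2,\ldots$ is independent over $Ba_0$ in $\MM$. This sequence is also indiscernible over $Ba_0$, so it is a Morley sequence of $\stp(a_1/Ba_0)$. Hence $\stp(a/C)$ is parallel to $\stp(a_1/Ba_0)$, and the lemma follows.
\end{proof}

The next lemma is the standard fact that a type of finite rank is non-orthogonal to a type of rank one. We include the proof to make clear that superstability is not used.

\begin{lemma}\label{lem:rankone}
Let $T$ be stable and let $q$ be a stationary type with $U(q)=m$, where $1\leq m<\omega$. There are a set $D$ containing the domain of $q$, a realization $a$ of the non-forking extension of $q$ to $D$, and a finite tuple $b$ such that $U(b/D)=1$ and $U(a/Db)=m-1$.
\end{lemma}

\begin{proof}
Let $C$ be the domain of $q$. Choose an extension $q'$ of $q$ of rank $m-1$ over an algebraically closed set $C'\supseteq C$, and let $a_1,a_2,\ldots$ be a Morley sequence of $q'$. As $q'$ is not parallel to $q$, the sequence is not independent over $C$. Let $k\geq1$ be least such that $a_1,\ldots,a_{k+1}$ is dependent over $C$. Then
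\[ m-1\geq U(a_{k+1}/Ca_1\ldots a_k)\geq U(a_{k+1}/C'a_1\ldots a_k)=m-1, \]
so $\Cb(q')\subseteq\acl(Ca_1\ldots a_k)$. Put $D=Ca_1\ldots a_{k-1}$ and $a=a_k$. Then $U(a/D)=m$, while $a$ has rank $m-1$ over $D\cup\Cb(q')$. So $U(a/Db)=m-1$ for some finite tuple $b$ from $\Cb(q')$. Since $b\in\acl(Da)$, the Lascar equality gives $U(b/D)=1$.
\end{proof}

Finally, the constant in (5) can be removed by taking powers.

\begin{lemma}\label{lem:capbound}
Every cap $P\subseteq\FF^N$ has at most $2.756^N$ elements.
\end{lemma}

\begin{proof}
For each $k$ the set $P^k$ is a cap in $\FF^{Nk}$, so $|P|\leq c^{1/k}\,2.756^N$. Let $k$ tend to infinity.
\end{proof}

\section{Symmetric sets}\label{sec:symmetric}

The aim of this section is to show that a stable $\aleph_0$-categorical theory can fail to be $\omega$-stable only if its algebraic closures have a great deal of symmetry.

\begin{defn}\label{defn:symmetric}
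Let $A$ be a \textit{real} set. A finite set $O\subseteq\acl(A)$ is \textit{symmetric over} $A$ if every permutation of $O$ is induced by an element of $\Aut(\MM/A)$. We say that $T$ \textit{has a symmetric set of size $n$} if some set with $n$ elements is symmetric over some real set.
\end{defn}

\begin{remark}\label{rmk:finitebase}
If $O$ is symmetric over $A$, then it is symmetric over any finite $A_0\subseteq A$ with $O\subseteq\acl(A_0)$. It is essential that $A$ be real. If imaginary parameters were allowed, any $n$ elements of an infinite indiscernible set would be symmetric over the code of the set that they form.
\end{remark}

The absence of symmetric sets is used only through the following lemma. It says that what $n$ independent realizations of a type know about the base is contained in an algebraically closed set that cannot tell the realizations apart.

\begin{lemma}\label{lem:key}
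Let $n\geq2$ and let $T$ be a stable theory with no symmetric set of size $n$. Let $M\preccurlyeq\MM$ be small, let $q$ be a non-algebraic complete type over $M$ in any sort of $\MM^{eq}$, and let $a_1,\ldots,a_n$ be realizations of $q$ that are independent over $M$. Then there is an algebraically closed set $E\subseteq\acl(a_1\ldots a_n)$ such that
\[ a_1\ldots a_n\dnf_EM\qquad\text{and}\qquad\tp(a_1/E)=\tp(a_2/E). \]
\end{lemma}

\begin{proof}
Put $X=\acl(a_1\ldots a_n)$ and regard $M$ as an infinite real tuple. Let $M=M_0,M_1,M_2,\ldots$ be a Morley sequence of the stationary type $\tp(M/X)$. Let $A$ be the union of the $M_i$, which is a real set, and put
\[ E=X\cap\acl(A). \]
Since $\Cb(M/X)\subseteq X\cap\dcl(A)\subseteq E$, we have $M\dnf_EX$. It remains to compare the types of $a_1$ and $a_2$ over $E$.

Let $\Gamma$ be the group of automorphisms that fix $A$ pointwise and $\{a_1,\ldots,a_n\}$ setwise. It preserves $X$ and $\acl(A)$, and hence $E$. We claim that $\Gamma$ induces every permutation of the $a_i$. The $a_i$ form an indiscernible set over $M$, so a given permutation is induced by some $\tau\in\Aut(\MM/M)$. As $\tau$ maps $X$ onto itself and fixes $M$, it preserves $\tp(M/X)$. Therefore $(\tau(M_i))_{i<\omega}$ is again a Morley sequence of $\tp(M/X)$, and so it has the same type over $X$ as $(M_i)_{i<\omega}$. Choose $\rho$ fixing $X$ pointwise and taking the first of these sequences to the second. Then $\rho\tau\in\Gamma$ induces the given permutation.

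Let $\mathbf{r}_i$ be the global non-forking extension of $\tp(a_i/E)$. Suppose that $\mathbf{r}_1\neq\mathbf{r}_2$. Then there is a formula $\varphi(x,y)$ such that the sets $Z_i=\{b:\varphi(x,b)\in\mathbf{r}_i\}$ satisfy $Z_1\neq Z_2$. The $Z_i$ are $E$-definable, and an element of $\Gamma$ that takes $a_i$ to $a_j$ takes $Z_i$ to $Z_j$. By the claim the $Z_i$ are pairwise distinct. Let $c\in E$ be a canonical parameter for $Z_1$. An element of $\Gamma$ fixes $c$ if and only if it preserves $Z_1$, and this happens if and only if it fixes $a_1$. So the $\Gamma$-orbit of $c$ is isomorphic, as a $\Gamma$-set, to $\{a_1,\ldots,a_n\}$. This orbit lies in $\acl(A)$, so it is a symmetric set of size $n$ over $A$, contrary to hypothesis. Hence $\mathbf{r}_1=\mathbf{r}_2$.
\end{proof}

We apply Lemma \ref{lem:key} twice. The first application is to types of rank one, and it has to be made in imaginary sorts as well as in the home sort.

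\begin{lemma}\label{lem:finiterank}
Let $n\geq2$ and let $T$ be stable and $\aleph_0$-categorical with no symmetric set of size $n$. Then every type of finite $U$-rank, in any sort of $\MM^{eq}$, is finitely based.
\end{lemma}

\begin{proof}
We use induction on the rank $m$. By Lemma \ref{lem:finbased} we may work with stationary types and replace them by parallel ones. The case $m=0$ is clear.

Let $m=1$. We may assume that the type is over a model $M$. Take $a_1,\ldots,a_n$ and $E$ as in Lemma \ref{lem:key}. Suppose that $a_1$ forks with $E$ over $M$. Then $a_1\in\acl(EM)$, and since $a_1\dnf_EM$ it follows that $a_1\in E$. But $a_1$ and $a_2$ have the same type over $E$, so $a_1=a_2$, which is absurd. Hence $\tp(a_1/EM)$ forks over neither $M$ nor $E$, and
\[ \Cb(a_1/M)=\Cb(a_1/EM)\subseteq E\subseteq\acl(a_1\ldots a_n). \]
Lemma \ref{lem:finbased} now shows that the type is finitely based.

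Let $m>1$, and take $D,a,b$ as in Lemma \ref{lem:rankone}. By induction $\tp(b/D)$ and $\tp(a/Db)$ are finitely based. So there is a finite $B\subseteq D$ with $U(b/B)=1$ and $U(a/Bb)=m-1$. Then $U(a/B)\leq U(ab/B)=m=U(a/D)$, and hence $a\dnf_BD$.
\end{proof}

Once a type of finite rank is known to be finitely based, Lemma \ref{lem:onebased} applies to it. A second use of Lemma \ref{lem:key} then gives a bound that does not depend on the type.

\begin{lemma}\label{lem:bound}
Under the hypotheses of Lemma \ref{lem:finiterank}, there is $R<\omega$ such that every $1$-type of finite $U$-rank has rank at most $R$.
\end{lemma}

\begin{proof}
There are finitely many types of real $(n+1)$-tuples over $\emptyset$. Let $R$ be the largest finite value of $U(a_{n+1}/a_1\ldots a_n)$ as $(a_1,\ldots,a_{n+1})$ ranges over such tuples.

Let $q$ be a non-algebraic $1$-type of finite rank. We may assume that it is over a model $M$. By Lemma \ref{lem:finiterank}, $q$ does not fork over some finite $B\subseteq M$. Take $a_1,\ldots,a_n$ and $E$ as in Lemma \ref{lem:key}. The types $\stp(a_1/EM)$ and $\stp(a_2/EM)$ are non-forking extensions of the same stationary type over $E$. So they are equal, and their canonical base $Z$ is contained in $E$. Since $U(a_1/B)=U(a_2/B)$ is finite, Lemma \ref{lem:onebased} gives
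\[ Z\subseteq\acl(Ba_1)\cap\acl(Ba_2)\subseteq\acl(M), \]
where the last inclusion holds because $a_1\dnf_Ma_2$. Therefore $a_1\dnf_ME$, and $\Cb(q)=Z\subseteq\acl(a_1\ldots a_n)$. If $a_{n+1}$ realizes the non-forking extension of $q$ to $Ma_1\ldots a_n$, it follows that $U(q)=U(a_{n+1}/a_1\ldots a_n)\leq R$.
\end{proof}

We can now prove the main result of the section.

\begin{thm}\label{thm:symmetric}
Let $T$ be stable and $\aleph_0$-categorical but not $\omega$-stable. Then for every $n$ there is a symmetric set of size $n$ over some finite real set.
\end{thm}

\begin{proof}
Suppose that this fails for some $n\geq2$. By Remark \ref{rmk:finitebase}, $T$ has no symmetric set of size $n$. Let $R$ be given by Lemma \ref{lem:bound}. Call a $1$-type \textit{large} if its $U$-rank is greater than $R$, where the value $\infty$ is allowed.

A large type does not have finite rank. In particular its rank is at least $R+2$, so it has a large forking extension. Moreover, the union $q$ of an increasing chain of large types is large. Otherwise, by Lemma \ref{lem:finiterank}, $q$ would not fork over a finite subset of its domain. That subset lies in the domain of some member of the chain, and this member would have the same finite rank as $q$.

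So if there were a large type, we could build an increasing chain $(q_\beta)_{\beta<\omega_1}$ in which each $q_{\beta+1}$ is a forking extension of $q_\beta$. This is impossible, since the union of the chain does not fork over some countable subset of its domain. Hence every $1$-type has finite rank and $T$ is superstable. By (2) of Theorem \ref{thm:known}, $T$ is $\omega$-stable, a contradiction.
\end{proof}

The theorem has the following consequence for types of real tuples.

\begin{cor}\label{cor:multiplicity}
Let $T$ be stable and $\aleph_0$-categorical. Suppose that some positive integer $n$ divides the multiplicity of no type $\tp(b/A)$ with $b$ and $A$ finite and real. Then $T$ is $\omega$-stable.
\end{cor}

\begin{proof}
Otherwise let the tuple $c$ enumerate a symmetric set of size $n$ over a finite real set $A$. The symmetric group on $n$ letters acts freely on the $A$-conjugates of $c$ by permuting coordinates, so their number is divisible by $n!$. Write $c=h(b)$ with $b$ a real tuple and $h$ a $\emptyset$-definable function. Since $c\in\acl(A)$, the rule $\stp(b'/A)\mapsto h(b')$ is a well defined map from the strong types extending $\tp(b/A)$ onto the $A$-conjugates of $c$. It commutes with $\Aut(\MM/A)$, so its fibres all have the same size. Thus $n!$ divides the multiplicity of $\tp(b/A)$.
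\end{proof}

\section{Finite axiomatizability}\label{sec:axioms}

In this section we show that a finite axiomatization bounds the size of symmetric sets. Until Theorem \ref{thm:notFA} the language is assumed to be relational.

\begin{defn}
A \textit{$C^k$ formula} is a formula in the variables $v_1,\ldots,v_k$ built from atomic formulas by boolean connectives and the counting quantifiers $\exists^{\geq m}v_i$, where $1\leq m<\omega$ and $1\leq i\leq k$.
\end{defn}

\begin{defn}
A real set $N$ is \textit{$k$-full} if the following holds for every tuple $\bar a$ from $N$ of length at most $k$ (including the empty tuple) and every $1$-type $r$ over $\bar a$. If $r$ is algebraic, then $N$ contains all realizations of $r$. If not, then $N$ contains infinitely many of them.
\end{defn}

\begin{lemma}\label{lem:full}
Let $T$ be $\aleph_0$-categorical and axiomatized by a set of sentences each of which is universal or $C^k$. Then every $k$-full set is the universe of an elementary substructure of $\MM$.
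\end{lemma}

\begin{proof}
Write $\bar v=(v_1,\ldots,v_k)$. For each of the countably many $C^k$ formulas $\varphi$, add a $k$-ary relation symbol $R_\varphi$. Let $T'$ consist of the universal axioms of $T$, the sentences $\forall\bar v\,R_\theta(\bar v)$ for the $C^k$ axioms $\theta$ of $T$, and the universal closures of
\begin{align*}
R_\varphi(\bar v)&\leftrightarrow\varphi\quad(\varphi\text{ atomic}), &
R_{\neg\varphi}(\bar v)&\leftrightarrow\neg R_\varphi(\bar v),\\
R_{\varphi\wedge\psi}(\bar v)&\leftrightarrow R_\varphi(\bar v)\wedge R_\psi(\bar v), &
R_{\exists^{\geq m}v_i\,\varphi}(\bar v)&\leftrightarrow\exists^{\geq m}v_i\,R_\varphi(\bar v).
\end{align*}
Then $T'$ axiomatizes an expansion of $T$ by definitions, so it is $\aleph_0$-categorical and has no finite models. Its axioms are $\forall\exists$, so it is model complete by (1) of Theorem \ref{thm:known}.

Expand $\MM$ to a model of $T'$ and give a $k$-full set $N$ the induced structure. The only parts of $T'$ that are not universal are the left to right implications in the last scheme, and these hold in $N$ by fullness. So $N\models T'$, and hence $N\preccurlyeq\MM$.
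\end{proof}

The next lemma is a version of Hrushovski's argument from \cite{Hru94}. A model can now be reached by adding elements one at a time, each of them generic over a short tuple, and such a step destroys only a bounded amount of symmetry.

\begin{lemma}\label{lem:primes}
Let $T$ be stable and $\aleph_0$-categorical, and suppose that every $k$-full set is an elementary substructure of $\MM$. Then for all sufficiently large primes $p$, $T$ has no symmetric set of size $p$.
\end{lemma}

\begin{proof}
By Remark \ref{rmk:RN} there is $\ell<\omega$ such that for each real tuple $\bar a$ of length at most $k$ there are at most $\ell$ $1$-types over $\acl(\bar a)$. Let $A$ be a finite real set and let $O\subseteq\acl(A)$ be a finite $A$-invariant set. For $B\supseteq A$, let $G(B)$ be the group of permutations of $O$ induced by $\Aut(\MM/B)$. We show that no prime greater than $\ell$ divides $|G(A)|$.

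Build finite real sets $A=B_0\subseteq B_1\subseteq\cdots$ as follows. At stage $i$ choose a tuple $\bar a_i$ from $B_i$ of length at most $k$ and a $1$-type $r_i$ over $\acl(\bar a_i)$. Let $b_i$ realize the non-forking extension of $r_i$ to $\acl(B_i)$, and put $B_{i+1}=B_i\cup\{b_i\}$. Arrange that every pair $(\bar a,r)$ that becomes available is chosen infinitely often. If $r_i$ is not algebraic, then $b_i\notin B_i$. If it is algebraic, then $b_i$ is its only realization. So $N=\bigcup_iB_i$ is $k$-full, and is therefore an elementary substructure. Thus $O\subseteq\acl(N)=\dcl(N)$, and $G(B_i)$ is trivial for large $i$.

It now suffices to show that $G(B_{i+1})$ has index at most $\ell$ in $G(B_i)$. The stabilizer $H$ of $r_i$ in $\Aut(\MM/B_i)$ has index at most $\ell$. Let $h\in H$. Both $b_i$ and $h(b_i)$ realize the unique non-forking extension of $r_i$ to $\acl(B_i)$. So some $g$ that fixes $\acl(B_i)$ pointwise takes $h(b_i)$ to $b_i$. Then $gh$ fixes $B_{i+1}$ pointwise and agrees with $h$ on $O$. Hence $G(B_{i+1})$ contains the image of $H$, as required.

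Finally, suppose that there is a symmetric set of prime size $p$ over $A$, and let $O$ be the set of $A$-conjugates of its elements. An automorphism over $A$ that induces a $p$-cycle on the symmetric set gives an element of $G(A)$ of order divisible by $p$. So $p\leq\ell$. By Remark \ref{rmk:finitebase} this proves the lemma.
\end{proof}

\begin{thm}\label{thm:Ck}
Let $T$ be a stable $\aleph_0$-categorical theory in a relational language. If, for some $k$, $T$ is axiomatized by a set of sentences each of which is universal or $C^k$, then $T$ is $\omega$-stable.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:full} and \ref{lem:primes} there is a prime $p$ such that $T$ has no symmetric set of size $p$. Apply Theorem \ref{thm:symmetric}.
\end{proof}

This answers the first question of the introduction.

\begin{thm}\label{thm:notFA}
No complete stable $\aleph_0$-categorical theory with infinite models is finitely axiomatizable.
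\end{thm}

\begin{proof}
Suppose that a sentence $\theta$ axiomatizes such a theory $T$. After passing to the reduct to the symbols in $\theta$, and replacing functions and constants by their graphs, we may assume that the language is finite and relational. Now $\theta$ is a $C^k$ sentence for some $k$, so $T$ is $\omega$-stable by Theorem \ref{thm:Ck}. By (4) of Theorem \ref{thm:known}, $\theta$ has a finite model. But all models of $T$ are infinite.
\end{proof}

\begin{cor}\label{cor:NIP}
Every finitely axiomatizable $\aleph_0$-categorical NIP theory has the strict order property.
\end{cor}

\begin{proof}
The theory is unstable by Theorem \ref{thm:notFA}, and an unstable NIP theory has the strict order property (Theorem II.4.7 of \cite{She}).
\end{proof}

\section{Generic caps}\label{sec:generic}

We now construct the theory that answers the second question, using the notation of Subsection \ref{subsec:rank}. As in \cite{Hru88}, we obtain $\aleph_0$-categoricity by bounding the rank function below by a slowly growing function of the dimension.

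\begin{defn}\label{defn:control}
For $n\geq1$ let $\varepsilon(n)$ be the least positive number of the form $m-\alpha r$, where $m,r$ are integers with $1\leq m\leq n$ and $r\geq0$. For $n\geq0$ put
\[ f(n)=\sum_{i=1}^n\frac{\varepsilon(i)}{i}. \]
\end{defn}

The function $\varepsilon$ is non-increasing and $0<\varepsilon(n)<\alpha$. Hence
\begin{equation}\label{eq:f}
f(n+m)\leq f(n)+\alpha m\quad(m,n\geq0),\qquad f(n+m)\leq f(n)+\varepsilon(n)\quad(1\leq m\leq n).
\end{equation}

\begin{lemma}\label{lem:alpha}
There is an irrational $\alpha\in(0,1/20)$ for which $f$ is unbounded.
\end{lemma}

\begin{proof}
Fix $N<\omega$ and a non-empty open interval $I\subseteq(0,1/20)$. Choose positive integers $s,t$ with $s/t\in I$, and then choose $n$ with $\sum_{i=1}^n1/(2ti)>N$. Let $\alpha\in I$ be irrational with $0<\alpha-s/t<1/(2nt^2)$. Suppose that $1\leq m\leq n$, $r\geq0$ and $m-\alpha r>0$. Then $m-(s/t)r>0$, so $m-(s/t)r\geq1/t$ and $r<nt$. It follows that $m-\alpha r\geq1/(2t)$. Thus $\varepsilon(n)\geq1/(2t)$ and $f(n)>N$.

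So for each $N$ there is a dense open subset of $(0,1/20)$ whose irrational points all satisfy $\sup f>N$. The lemma follows from the Baire category theorem.
\end{proof}

From now on $\alpha$ is as in Lemma \ref{lem:alpha}.

\begin{defn}
Let $K_\alpha$ be the class of finite spaces $A$ such that $P^A$ is a cap and $\delta(X)\geq f(\dim X)$ for every subspace $X$ of $A$.
\end{defn}

The class $K_\alpha$ is closed under subspaces and contains every finite space in which $P$ is empty. Taking $X=\{0\}$ shows that $0\notin P^A$ for $A\in K_\alpha$. The zero subspace is strong in every member of $K_\alpha$.

\begin{lemma}\label{lem:amalgam}
Let $B,C\in K_\alpha$ with $A\leq B$ and $A\leq C$, and let $D=B\oplus_AC$. Then $D\in K_\alpha$ and $B,C\leq D$.
\end{lemma}

\begin{proof}
Suppose that $x,y,z\in P^D$ have sum zero. Two of them lie in the same one of $B$ and $C$, and then so does the third. Hence $x=y=z$, and $P^D$ is a cap.

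Let $X$ be a subspace of $D$, and write $X_A,X_B,X_C$ for its intersections with $A,B,C$. Put $Y=X_B+X_C$. All points of $P$ in $X$ lie in $X_B\cup X_C$, so
\[ \delta(Y)=\delta(X_B)+\delta(X_C)-\delta(X_A),\qquad\delta(X)=\delta(Y)+\dim X-\dim Y. \]
By (3) of Fact \ref{fact:rank}, $X_A$ is strong in both $X_B$ and $X_C$. In particular, if $X\supseteq B$, then $\delta(X)\geq\delta(X_B)=\delta(B)$. So $B\leq D$, and in the same way $C\leq D$.

By the first inequality in \eqref{eq:f}, it remains only to show that $\delta(Y)\geq f(\dim Y)$. By symmetry we may assume that $n=\dim X_B\geq\dim X_C$. Put $m=\dim X_C-\dim X_A$, so that $m\leq n$ and $\dim Y=n+m$. If $m=0$, then $Y=X_B$ and we are done. Otherwise $\delta(X_C)-\delta(X_A)$ has the form $m-\alpha r$, and it is positive by (2) of Fact \ref{fact:rank}. So it is at least $\varepsilon(n)$, and \eqref{eq:f} gives $\delta(Y)\geq f(n)+\varepsilon(n)\geq f(n+m)$.
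\end{proof}

Amalgamation over the zero subspace gives joint embedding. So Fra\"iss\'e's construction for strong embeddings (see \cite{BdSh} or \cite{Wag}) applies to $(K_\alpha,\leq)$ and yields the following.

\begin{fact}\label{fact:generic}
There is a countably infinite space $\gen$ with the following properties.
\begin{enumerate}
\item $\gen$ is the union of a chain $A_0\leq A_1\leq\cdots$ of members of $K_\alpha$.
\item If $A\leq\gen$ and $A\leq B\in K_\alpha$, then $B$ embeds in $\gen$ over $A$ with strong image.
\item Every isomorphism between strong subspaces of $\gen$ extends to an automorphism.
\end{enumerate}
\end{fact}

We call $\gen$ the \textit{generic cap} for $\alpha$ and write $T_\alpha$ for its theory. Every finite subspace of a model of $T_\alpha$ belongs to $K_\alpha$, since this is expressed by universal sentences.

\begin{lemma}\label{lem:closure}
Let $X$ be a finite subset of a model $V$ of $T_\alpha$. Among the finite subspaces of $V$ that contain $X$ there is a unique one, $\cl(X)$, on which $\delta$ is least. It is the smallest strong subspace of $V$ containing $X$, and its dimension is bounded in terms of $|X|$.
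\end{lemma}

\begin{proof}
The span of $X$ has rank at most $|X|$. Any finite subspace $B$ with $\delta(B)\leq|X|$ satisfies $f(\dim B)\leq|X|$, which bounds its dimension. So $\delta$ takes finitely many values on such subspaces, and some $B\supseteq X$ attains the minimum. Clearly $B\leq V$. If $X\subseteq B'\leq V$, then $B\cap B'\leq B$, so $\delta(B\cap B')=\delta(B)$ by minimality. By (2) of Fact \ref{fact:rank} we get $B\subseteq B'$. This also proves uniqueness.
\end{proof}

\begin{defn}
Put $d(X)=\delta(\cl(X))$. A subspace $W$ of a model of $T_\alpha$ is \textit{closed} if $\cl(X)\subseteq W$ for every finite $X\subseteq W$. Thus a finite subspace is closed if and only if it is strong.
\end{defn}

\begin{thm}\label{thm:categorical}
The theory $T_\alpha$ is $\aleph_0$-categorical. Every isomorphism between closed subspaces of a model of $T_\alpha$ is an elementary map.
\end{thm}

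\begin{proof}
By (3) of Fact \ref{fact:generic}, the orbit of a tuple $\bar a$ under $\Aut(\gen)$ is determined by the isomorphism type of $(\cl(\bar a),\bar a)$. By Lemma \ref{lem:closure} there are finitely many such isomorphism types for each length of $\bar a$. So $T_\alpha$ is $\aleph_0$-categorical.

Let $g:W\to W'$ be an isomorphism between closed subspaces of $V\models T_\alpha$, and let $\bar a$ be a finite tuple from $W$. Then $\cl(\bar a)$ is the unique subspace of least rank among the finite subspaces of $W$ that contain $\bar a$, and likewise in $W'$. So $g$ maps $\cl(\bar a)$ onto $\cl(g(\bar a))$. Both closures lie in a countable elementary substructure of $V$, which is isomorphic to $\gen$, and both are strong in it. Hence $\bar a$ and $g(\bar a)$ have the same type.
\end{proof}

\begin{thm}\label{thm:stable}
The theory $T_\alpha$ is stable.
\end{thm}

\begin{proof}
Every set of size at most $2^{\aleph_0}$ lies in a closed subspace $C$ of $\MM$ of size at most $2^{\aleph_0}$. We show that there are at most $2^{\aleph_0}$ $1$-types over such a $C$.

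Let $a\in\MM$. For finite closed $B\subseteq C$ put $d(a/B)=d(Ba)-\delta(B)$, which is non-negative. Suppose that $B\subseteq B'$ are two such subspaces, and let $F=\cl(Ba)$. Then $\delta(F\cap B')\geq\delta(B)$, so (1) of Fact \ref{fact:rank} gives
\[ \delta(F+B')\leq\delta(B')+d(a/B)-\alpha\,e(F,B'). \]
Also $d(F+B')=d(B'a)=\delta(B')+d(a/B')$, because $F\subseteq\cl(B'a)$. Therefore
\begin{equation}\label{eq:defect}
\alpha\,e(F,B')+\bigl(\delta(F+B')-d(F+B')\bigr)\leq d(a/B)-d(a/B').
\end{equation}
Both terms on the left are non-negative. In particular $d(a/B)$ does not increase as $B$ grows.

Let $\gamma$ be the infimum of the numbers $d(a/B)$. Choose finite closed subspaces $B_0\subseteq B_1\subseteq\cdots$ of $C$ such that $\eta_i=d(a/B_i)-\gamma$ tends to $0$. Put $D_i=\cl(B_ia)$, $D=\bigcup_iD_i$ and $W=D+C$. Every finite subset of $W$ lies in a subspace $D_i+B'$, where $i$ is as large as we please and $B'$ is finite and closed with $B_i\subseteq B'\subseteq C$. For such a subspace \eqref{eq:defect} gives
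\begin{equation}\label{eq:small}
\alpha\,e(D_i,B')\leq\eta_i\qquad\text{and}\qquad\delta(D_i+B')-d(D_i+B')\leq\eta_i.
\end{equation}
When $\eta_i<\alpha$ the first inequality forces $e(D_i,B')=0$. So every point of $P$ in $W$ lies in $D\cup C$, that is, $W=D\oplus_{D\cap C}C$.

We claim that $W$ is closed. If not, there is a finite $X\subseteq W$ such that $Y=\cl(X)$ is not contained in $W$. By Lemma \ref{lem:closure}, the number $\eta=\delta(Y\cap W)-\delta(Y)$ is positive. Choose $Z=D_i+B'$ as above with $Y\cap W\subseteq Z$ and $\eta_i<\eta$. Then $Y\cap Z=Y\cap W$, so
\[ d(Z)\leq\delta(Z+Y)\leq\delta(Z)-\eta. \]
This contradicts the second inequality in \eqref{eq:small} and proves the claim.

By Theorem \ref{thm:categorical}, $\tp(a/C)$ is determined by the isomorphism type of $(W,a)$ over $C$. Since $W$ is a free join, this is determined by the countable set $D\cap C$ together with the isomorphism type of the countable structure $(D,a)$ over it. There are at most $2^{\aleph_0}$ possibilities for these data.
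\end{proof}

\section{A stable $\aleph_0$-categorical theory that is not pseudofinite}\label{sec:example}

In this section we find a sentence of $T_\alpha$ which says, in effect, that the cap $P$ is very large. Let $Q$ be the set of non-zero vectors of $\FF^7$ whose coordinates all lie in $\{0,1\}$. Thus $|Q|=127$.

\begin{defn}
Let $\sigma$ be the sentence which says that the universe is a vector space over $\FF$, that $P$ is a cap not containing $0$, and that
\[ \forall(x_s)_{s\in Q}\ \exists y_1\ldots\exists y_7\ \bigwedge_{s\in Q}P(x_s+s_1y_1+\cdots+s_7y_7). \]
\end{defn}

\begin{lemma}\label{lem:true}
The sentence $\sigma$ holds in $\gen$.
\end{lemma}

\begin{proof}
Only the displayed clause needs proof. Let $(a_s)_{s\in Q}$ be elements of $\gen$, not necessarily distinct, and let $A$ be their closure. Let $B$ be the vector space $A\times\FF^7$, identify $A$ with $A\times\{0\}$, and put
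\[ P^B=P^A\cup\{(a_s,s):s\in Q\}. \]
Let $\pi:B\to\FF^7$ be the projection. We show that $B\in K_\alpha$ and $A\leq B$.

The set $\{0,1\}^7$ is a cap. So three points of $P^B$ with sum zero have the same image $s$ under $\pi$. If $s=0$, they are equal because $P^A$ is a cap. If $s\neq0$, they are all equal to $(a_s,s)$. Thus $P^B$ is a cap.

Let $X$ be a subspace of $B$ and let $u=\dim\pi(X)=\dim X-\dim(X\cap A)$. A vector in $\pi(X)$ is determined by its values on a suitable set of $u$ coordinates. So $\pi(X)$ contains at most $2^u$ points of $\{0,1\}^7$, one of which is $0$. Hence at most $2^u-1$ points of $P^B$ lie in $X\setminus A$. Now $2^u-1\leq19u$ for $0\leq u\leq7$, and $20\alpha<1$. Therefore
\[ \delta(X)\geq\delta(X\cap A)+u-19\alpha u\geq\delta(X\cap A)+\alpha u. \]
Taking $X\supseteq A$ shows that $A\leq B$. For arbitrary $X$, \eqref{eq:f} gives $\delta(X)\geq f(\dim X-u)+\alpha u\geq f(\dim X)$. So $B\in K_\alpha$.

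By Fact \ref{fact:generic} there is an embedding $g:B\to\gen$ over $A$. Let $y_1,\ldots,y_7$ be the images under $g$ of the standard basis vectors of $\{0\}\times\FF^7$. Then $a_s+\sum_is_iy_i=g(a_s,s)$ lies in $P$ for every $s\in Q$.
\end{proof}

\begin{lemma}\label{lem:nofinite}
The sentence $\sigma$ has no finite model.
\end{lemma}

\begin{proof}
Suppose that $V$ is a model of $\sigma$ with $3^N$ elements. The set $P$ is non-empty and omits $0$, so $N\geq1$. The displayed clause of $\sigma$ says that the map
\[ P^Q\times V^7\to V^Q,\qquad\bigl((z_s)_{s\in Q},y_1,\ldots,y_7\bigr)\mapsto\Bigl(z_s-\sum_is_iy_i\Bigr)_{s\in Q} \]
is onto. Hence $|P|^{127}\geq3^{120N}$. Lemma \ref{lem:capbound} gives $|P|\leq2.8^N$, so $3^{120}\leq2.8^{127}$, that is, $(15/14)^{127}\leq3^7$. But $(15/14)^{18}>1+18/14+153/196>3$, so already $(15/14)^{126}>3^7$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:notPSF}
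There is a complete stable $\aleph_0$-categorical theory in a finite language that is not pseudofinite.
\end{thm}

\begin{proof}
The theory $T_\alpha$ is $\aleph_0$-categorical by Theorem \ref{thm:categorical} and stable by Theorem \ref{thm:stable}. It contains $\sigma$ by Lemma \ref{lem:true}, and $\sigma$ has no finite model by Lemma \ref{lem:nofinite}.
\end{proof}

\begin{remark}
Theorem \ref{thm:notPSF} shows that Theorem \ref{thm:notFA} could not have been obtained by the classical route of producing finite models. By (4) of Theorem \ref{thm:known}, $T_\alpha$ is not $\omega$-stable. We do not know whether there is any pseudofinite stable $\aleph_0$-categorical theory that is not $\omega$-stable.
\end{remark}

\end{document}
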